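\documentclass[12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\head}[1]{\medskip\textbf{#1}\hspace{0.4em}}
\newcommand{\Hb}{\widehat{H}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\D}{\mathbf{\Delta}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\id}{\operatorname{id}}

\title{Means, Kan fibrations, and bounded cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\head{The Mapping theorem.}
The bounded cohomology $\Hb^*(K)$ of a simplicial set $K$ is the cohomology of its complex of bounded real cochains, and the supremum norm induces a seminorm on it. Singular sets and classifying spaces give the bounded cohomology of spaces and of groups. By Gromov's Mapping theorem \cite{Gr}, a map of path-connected spaces induces an isometric isomorphism in bounded cohomology if it is surjective on fundamental groups and the kernel is amenable.

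Ivanov \cite{I} gave a simplicial form of this theory. His Theorem A says that a locally trivial bundle with fiber $K(\pi,n)$, $n>1$, over an arbitrary simplicial set induces an isometric isomorphism. His Theorem B says the same about an epimorphism of groups with amenable kernel. From these he deduces the Mapping theorem for Kan simplicial sets. In both theorems the seminorm is controlled by averaging with an invariant mean.

\head{Non-amenable fibers.}
A group $N$ is \emph{boundedly acyclic} if $\Hb^n(N)=0$ for all $n>0$. Moraschini and Raptis \cite{MR1,MR2} proved that an epimorphism with boundedly acyclic kernel still induces an isomorphism. Li, Moraschini, and Raptis \cite{LMR} extended this to Kan fibrations over an arbitrary connected base. These arguments do not give isometries, and in the introduction to \cite{MR1} it is considered likely that isometry fails in general.

For an arbitrary epimorphism, Bouarich \cite{Bo} proved that the induced map is injective in degree $2$, and Huber \cite{Hu} that it is isometric in that degree. Injectivity in higher degrees is a classical question; see \cite{CFLM} and the references there. We will show that injectivity and isometry hold in all degrees, with no assumption on the kernel or on the homotopy groups of the fiber.

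\head{The main theorems.}
By an \emph{isometric embedding} we mean an injective linear map preserving the seminorm. Coefficients are allowed in any \emph{dual local system} on the base, that is, a local system of dual Banach spaces as in Section~\ref{means}. The constant system $\R$ is an example.

\begin{main}
Let $B$ be any simplicial set, $V$ a dual local system on $B$, and $p\colon E\to B$ a Kan fibration with non-empty connected fibers. Then
\[
p^*\colon \Hb^n(B,V)\longrightarrow \Hb^n(E,p^*V)
\]
is an isometric embedding for every $n$, and has a left inverse of norm $\leqslant1$. If $B$ is connected and the fundamental group of the fiber is boundedly acyclic, then $p^*$ is an isometric isomorphism.
\end{main}

See Corollary~\ref{connected}. The surjectivity in the last assertion is quoted from \cite{LMR}.

\begin{main}
Every epimorphism of groups $p\colon G\to Q$ induces isometric embeddings $\Hb^n(Q,V)\to\Hb^n(G,V)$ for all $n$ and all dual Banach $Q$-modules $V$. For $V=\R$ they have a left inverse $\Hb^*(G)\to\Hb^*(Q)$ of norm $\leqslant 1$ which is a homomorphism of algebras.
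\end{main}

See Theorem~\ref{epi}. In particular, quotients of boundedly acyclic groups are boundedly acyclic. Also, the isomorphisms of \cite{MR1,MR2} are isometric, contrary to the expectation mentioned above.

Connectedness of the fiber can be weakened, and we find the exact condition.

\begin{main}
Let $p\colon E\to B$ be a Kan fibration with connected base and non-empty fiber $F$. Then $p$ induces isometric embeddings in all degrees for all dual local systems on $B$ if and only if the set $\pi_0(F)$ carries a $\pi_1(B)$-invariant mean.
\end{main}

See Theorem~\ref{fibration}. For the covering defined by a subgroup, this is a theorem of Monod and Popa \cite{MP}.

\head{Applications.}
The Mapping theorem now takes the following form.

\begin{main}
Let $f\colon K\to L$ be a map of connected Kan simplicial sets, or of path-connected spaces, which is surjective on fundamental groups. Then $f^*\colon\Hb^*(L)\to\Hb^*(K)$ is an isometric embedding. It is an isometric isomorphism if the kernel of $\pi_1(K)\to\pi_1(L)$ is boundedly acyclic.
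\end{main}

See Corollary~\ref{maps}. Since every group is a quotient of a free group, Theorem B also applies to the bounded cohomology of the free group $F_2$ of rank two. This is infinite-dimensional in degrees $2$ and $3$ by Brooks \cite{Br} and Soma \cite{So}, and many cup products in it are known to vanish \cite{BM,He,AB,BF}. Non-vanishing in degree $4$ was announced in a preprint of Kastenholz \cite{Kas}, although \cite{BF} lists degree $4$ as open for hyperbolic surfaces. We know of no earlier non-vanishing result for $F_2$ in degrees $\geqslant5$.

\begin{main}
Let $G$ be an acylindrically hyperbolic group, for example $F_2$ or a hyperbolic surface group. For every countable group $Q$ there is a surjective homomorphism of graded algebras $\Hb^*(G)\to\Hb^*(Q)$ of norm $\leqslant1$. For every $n\geqslant2$ the space $\Hb^n(G)$ has dimension at least the continuum, even modulo the classes of seminorm zero.
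\end{main}

See Theorem~\ref{universal}. It follows that every non-amenable group has non-zero bounded cohomology, with suitable dual coefficients, in all degrees $n\geqslant2$. See Corollary~\ref{dimension}. This settles the question of Monod \cite{M2} whether the bounded-cohomological dimension of a group can be finite and non-zero.

\head{The method.}
A non-amenable group has no invariant mean, but every group has a mean $e$ such that $e*\mu*e=e$ for all means $\mu$. This is an instance of a classical fact about minimal ideals in compact affine semigroups; see \cite{CC,BJM}. It is close in spirit to the double ergodicity of the Poisson boundary \cite{Kai}. The new point is that such a mean on the kernel of $G\to Q$ yields a homomorphic section from $Q$ to the semigroup of means on $G$. Integrating cochains against this section, one variable at a time, proves Theorem B. For fibrations we follow \cite{I} in passing to a Postnikov tower.

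\head{The structure of the paper.}
Section~\ref{means} introduces mean sections of simplicial maps. Section~\ref{groups} contains the main idea and the proof of Theorem B. Section~\ref{bundles} treats Eilenberg--MacLane bundles, and Section~\ref{fibrations} deduces Theorems A, C, and D. Theorem E is proved in Section~\ref{free}, which does not use Sections~\ref{bundles} and~\ref{fibrations}. Two lemmas of a standard nature are proved in the appendix.

\section{Mean sections}\label{means}

\head{Means.}
A \emph{mean} on a set $X$ is a positive linear functional $\mu$ on $\ell^\infty(X)$ with $\mu(1)=1$. We write $\mu(f)=\int f\,d\mu$, and denote by $\delta_x$ the evaluation at $x$. The set $\M(X)$ of means is convex and weak$^*$ compact. A map $\varphi\colon X\to Y$ induces a map $\varphi_*\colon\M(X)\to\M(Y)$. For $X\subset Y$ we use it to regard $\M(X)$ as a subset of $\M(Y)$.

The \emph{product} of $\mu\in\M(X)$ and $\nu\in\M(Y)$ is the mean on $X\times Y$ given by
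\[
(\mu\otimes\nu)(f)=\int\Bigl(\int f(x,y)\,d\nu(y)\Bigr)d\mu(x).
\]
The order of integration matters, and we will never change it. The product is associative, and for any maps $\varphi,\psi$
\begin{equation}\label{product}
(\varphi\times\psi)_*(\mu\otimes\nu)=\varphi_*\mu\otimes\psi_*\nu .
\end{equation}
In particular, a projection omitting some coordinates takes $\mu_1\otimes\dots\otimes\mu_n$ to the product of the remaining factors. Also, a product of invariant means on groups is invariant.

If $W$ is a Banach space and $f\colon X\to W^*$ is bounded, then $\int f\,d\mu\in W^*$ is defined as the functional $w\mapsto\int\langle f(x),w\rangle\,d\mu(x)$. Its norm is at most $\|f\|_\infty$, and this integral commutes with adjoints of bounded operators.

\head{Local systems and cochains.}
Let $B$ be a simplicial set. An edge $\varepsilon\in B_1$ goes from $v=\partial_1\varepsilon$ to $w=\partial_0\varepsilon$. A \emph{local system} assigns an object $V_v$ to every vertex and an isomorphism $\varepsilon^*\colon V_w\to V_v$ to every edge, so that $(\partial_1\omega)^*=(\partial_2\omega)^*\circ(\partial_0\omega)^*$ for all $\omega\in B_2$. It is a \emph{dual local system} if $V_v=W_v^*$ for Banach spaces $W_v$ and each $\varepsilon^*$ is the adjoint of a linear isometric isomorphism.

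For a simplex $\sigma$, let $v_\sigma$ be its $0$th vertex and $\varepsilon_\sigma$ the edge spanned by its vertices $0,1$. The space $C^n_b(B,V)$ consists of the bounded families $c(\sigma)\in V_{v_\sigma}$, $\sigma\in B_n$. The coboundary is
\begin{equation}\label{coboundary}
\partial^*c(\sigma)=\varepsilon_\sigma^*\,c(\partial_0\sigma)+\sum_{i=1}^{n+1}(-1)^i\,c(\partial_i\sigma),
\end{equation}
and $\Hb^*(B,V)$ is the cohomology of this complex.

The \emph{classifying space} $\B G$ of a group $G$ has $G^n$ as its set of $n$-simplices. The operators $\partial_0$ and $\partial_n$ omit the first and the last entry of $(g_1,\dots,g_n)$. For $0<i<n$ the operator $\partial_i$ replaces $g_i,g_{i+1}$ by $g_ig_{i+1}$. A dual Banach $G$-module $V$ is a dual local system on $\B G$, and $\Hb^*(G,V)=\Hb^*(\B G,V)$.

\head{Mean sections.}
Let $p\colon E\to B$ be a simplicial map, and let $L(\sigma)=p^{-1}(\sigma)\subset E_n$ be the set of lifts of $\sigma\in B_n$. A \emph{mean section} of $p$ is a family of means $\mu_\sigma\in\M(L(\sigma))$ such that
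\[
(\partial_i)_*\,\mu_\sigma=\mu_{\partial_i\sigma}
\]
for all $\sigma$ of positive dimension and all $i$. Nothing is required of the degeneracy operators. The coherent families of averaging operators in \cite[Section 6]{I} are the model for this notion.

\begin{lemma}\label{retraction}
If $p$ has a mean section and $V$ is a dual local system on $B$, then $p^*\colon C_b^*(B,V)\to C_b^*(E,p^*V)$ has a left inverse $T$ which is a cochain map of norm $\leqslant1$. Hence $p$ induces isometric embeddings in bounded cohomology with coefficients in $V$.
\end{lemma}

\begin{proof}
On $L(\sigma)$ a cochain $c$ takes values in the single space $V_{v_\sigma}$. Put
\[
Tc(\sigma)=\int_{L(\sigma)}c\,d\mu_\sigma .
\]
Then $\|T\|\leqslant1$ and $Tp^*=\id$. For every $x\in L(\sigma)$ the edge $\varepsilon_x$ acts on $p^*V$ as $\varepsilon_\sigma^*$, and this operator commutes with integrals. Also $\int c(\partial_ix)\,d\mu_\sigma(x)=Tc(\partial_i\sigma)$. Integrating (\ref{coboundary}) therefore gives $T\partial^*=\partial^*T$. It follows that $p^*$ is injective in cohomology, and $\|\alpha\|=\|Tp^*\alpha\|\leqslant\|p^*\alpha\|\leqslant\|\alpha\|$ for every class $\alpha$.
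\end{proof}

\begin{lemma}\label{composition}
If $p\colon E\to B$ and $p'\colon E'\to E$ have mean sections, then so does $p\circ p'$. If the restriction of a map $E\to B$ to a simplicial subset has a mean section, then so does the map itself.
\end{lemma}

\begin{proof}
Given mean sections $\mu,\mu'$ of $p,p'$, put $\nu_\sigma(f)=\int\mu'_x(f)\,d\mu_\sigma(x)$. If $f$ is a bounded function on the lifts of $\partial_i\sigma$ to $E'$, then
\[
\nu_\sigma(f\circ\partial_i)=\int\mu'_{\partial_ix}(f)\,d\mu_\sigma(x)=\int\mu'_y(f)\,d\mu_{\partial_i\sigma}(y)=\nu_{\partial_i\sigma}(f).
\]
For the second assertion, push the means forward by the inclusion.
\end{proof}

\section{Absorbing means and epimorphisms}\label{groups}

\head{Convolution.}
Let $G$ be a group. The \emph{convolution} $\mu*\nu$ of $\mu,\nu\in\M(G)$ is the image of $\mu\otimes\nu$ under the multiplication map:
\[
(\mu*\nu)(f)=\int\Bigl(\int f(xy)\,d\nu(y)\Bigr)d\mu(x).
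\]
It is associative. For fixed $\nu$ and $f$ the inner integral is a fixed bounded function of $x$. Hence the map $\mu\mapsto\mu*\nu$ is affine and weak$^*$ continuous for every $\nu$. Continuity in $\nu$ will not be needed.

Call a mean $e$ on a group $N$ \emph{absorbing} if $e*\mu*e=e$ for all $\mu\in\M(N)$. A left invariant mean, when it exists, is absorbing.

\begin{lemma}\label{absorbing}
Every group $N$ has an absorbing mean. If $e$ and $e'$ are absorbing, then $e*\mu*e'=e*e'$ for all $\mu\in\M(N)$.
\end{lemma}

\begin{proof}
Let $S=\M(N)$. By compactness and Zorn's lemma there is a minimal non-empty closed convex subset $J\subset S$ with $S*J\subset J$. For $\lambda\in J$ the set $S*\lambda$ is a continuous affine image of $S$. So it is a closed convex subset of $J$, and it is stable under left multiplication by $S$. By minimality $S*\lambda=J$.

Let $\nu\in J$. The map $\lambda\mapsto\lambda*\nu$ is a continuous affine map of $J$ to itself. By the Markov--Kakutani theorem it has a fixed point $\lambda$. Every $\kappa\in J$ has the form $\mu*\lambda$ with $\mu\in S$, and hence
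\[
\kappa*\nu=\mu*\lambda*\nu=\mu*\lambda=\kappa .
\]
Thus $\kappa*\nu=\kappa$ for all $\kappa,\nu\in J$. If $e\in J$ and $\mu\in S$, then $\mu*e\in J$, and so $e*(\mu*e)=e$.

Finally, if $e,e'$ are absorbing, then
\[
e*\mu*e'=e*\mu*(e'*e*e')=\bigl(e*(\mu*e')*e\bigr)*e'=e*e'. \qedhere
\]
\end{proof}

\begin{theorem}\label{section}
Let $p\colon G\to Q$ be an epimorphism of groups. There are means $s(q)\in\M(p^{-1}(q))$, $q\in Q$, such that $s(q)*s(q')=s(qq')$ for all $q,q'\in Q$.
\end{theorem}

\begin{proof}
Let $\M_q=\M(p^{-1}(q))\subset\M(G)$. Then $\M_q*\M_{q'}\subset\M_{qq'}$. Choose an absorbing mean $e\in\M_1$ on the kernel of $p$.

Let $\mu,\mu'\in\M_q$, and choose any $\nu\in\M_{q^{-1}}$. Both $\nu*\mu'$ and $\mu*\nu$ can be modified by inserting $e$ without leaving $\M_1$. Applying the absorbing property to $\nu*e*\mu'$ and to $\mu*e*\nu$, we get
\[
e*\mu*e=e*\mu*(e*\nu*e*\mu'*e)=(e*\mu*e*\nu*e)*\mu'*e=e*\mu'*e .
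\]
So $s(q)=e*\mu*e\in\M_q$ does not depend on the choice of $\mu\in\M_q$. For $\mu\in\M_q$ and $\mu''\in\M_{q'}$ the mean $\mu*e*e*\mu''$ lies in $\M_{qq'}$. Therefore
\[
s(q)*s(q')=e*(\mu*e*e*\mu'')*e=s(qq'). \qedhere
\]
\end{proof}

\begin{theorem}\label{epi}
If $p\colon G\to Q$ is an epimorphism, then $\B p\colon\B G\to\B Q$ has a mean section. Hence $p$ induces isometric embeddings $\Hb^n(Q,V)\to\Hb^n(G,V)$ for all $n$ and all dual Banach $Q$-modules $V$. For $V=\R$ the left inverse $T$ preserves cup products.
\end{theorem}

\begin{proof}
The set of lifts of $\sigma=(q_1,\dots,q_n)$ is $p^{-1}(q_1)\times\dots\times p^{-1}(q_n)$. Put
\[
\mu_\sigma=s(q_1)\otimes\dots\otimes s(q_n).
\]
By (\ref{product}), the operators $\partial_0$ and $\partial_n$ omit the first and the last factor. For $0<i<n$ the operator $\partial_i$ replaces $s(q_i)\otimes s(q_{i+1})$ by $s(q_i)*s(q_{i+1})=s(q_iq_{i+1})$. So $\mu$ is a mean section, and Lemma~\ref{retraction} applies.

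The cup product of real cochains is $(c\cup c')(g_1,\dots,g_n)=c(g_1,\dots,g_k)\,c'(g_{k+1},\dots,g_n)$. The iterated integral of such a function is the product of the two integrals. Hence $T(c\cup c')=Tc\cup Tc'$.
\end{proof}

\begin{corollary}
Let $N$ be a normal subgroup of $G$, and $Q=G/N$.
\begin{enumerate}
\item[(a)] If $\Hb^n(G)=0$, then $\Hb^n(Q)=0$.
\item[(b)] If $N$ is boundedly acyclic, then $\Hb^*(Q,V)\to\Hb^*(G,V)$ is an isometric isomorphism for every dual Banach $Q$-module $V$.
\item[(c)] Every $Q$-invariant class in $\Hb^2(N)$ extends to $G$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is immediate. The map in (b) is bijective by \cite{MR2}. Part (c) follows from the exact sequence $\Hb^2(G)\to\Hb^2(N)^Q\to\Hb^3(Q)\to\Hb^3(G)$ of \cite{Bo}, \cite[Section 12]{M1}, because its last map is injective.
\end{proof}

\section{Mean sections of Eilenberg--MacLane bundles}\label{bundles}

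\head{Trivializations.}
Let $\D[q]$ be the simplicial set whose $r$-simplices are the non-decreasing maps $\theta\colon[r]\to[q]$. A map $p\colon E\to B$ is a \emph{locally trivial bundle} with fiber $K$ if for every $\sigma\in B_q$ the pull-back of $p$ along the map $\D[q]\to B$ defined by $\sigma$ is isomorphic over $\D[q]$ to $\D[q]\times K$. An isomorphism $t$ from $\D[q]\times K$ to the pull-back is a \emph{trivialization over} $\sigma$. It determines
\begin{itemize}
\item a bijection $K_q\to L(\sigma)$, by restriction to the simplices over $\id_{[q]}$;
\item for each $j\in[q]$ an isomorphism $t_j\colon K\to F_{v_j}$ onto the fiber over the $j$th vertex of $\sigma$;
\item a trivialization over each face of $\sigma$, with the same isomorphisms $t_j$ at the vertices of that face.
\end{itemize}
Under these bijections $\partial_i\colon L(\sigma)\to L(\partial_i\sigma)$ becomes $\partial_i\colon K_q\to K_{q-1}$.

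To construct a mean section it is therefore enough to assign a mean $\mu^t\in\M(K_q)$ to every pair $(\sigma,t)$, subject to two conditions.
\begin{enumerate}
\item[(F)] The operator $\partial_i$ takes $\mu^t$ to the mean assigned to the induced trivialization over $\partial_i\sigma$.
\item[(I)] If $t,t'$ are trivializations over $\sigma$, then the bijection of $K_q$ induced by $\Phi=(t')^{-1}\circ t$ takes $\mu^t$ to $\mu^{t'}$.
\end{enumerate}

\begin{lemma}\label{one}
For any group $\pi$, every locally trivial bundle with fiber $\B\pi$ has a mean section.
\end{lemma}

\begin{proof}
For a vertex $v$ of $B$, the set $\pi_v$ of edges of $F_v$ is a group, with $\partial_2\omega\cdot\partial_0\omega=\partial_1\omega$ for the $2$-simplices $\omega$ of $F_v$. Choose an absorbing mean on each $\pi_v$. Given $(\sigma,t)$, the isomorphisms $t_j$ identify $\pi$ with $\pi_{v_j}$ and so give absorbing means $e_0,\dots,e_q$ on $\pi$. Define a mean on $\pi^q$ by
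\[
\mu^t=(e_0*e_1)\otimes(e_1*e_2)\otimes\dots\otimes(e_{q-1}*e_q).
\]
By Lemma~\ref{absorbing}, $(e_{i-1}*e_i)*(e_i*e_{i+1})=e_{i-1}*e_{i+1}$. With (\ref{product}) this proves (F).

To prove (I), let $e'_0,\dots,e'_q$ be the means given by $t'$. For $i\leqslant j$ the automorphism $\Phi$ of $\D[q]\times\B\pi$ acts on the edges over $(i,j)$ by a bijection $\Phi_{ij}\colon\pi\to\pi$, and $e'_j=(\Phi_{jj})_*e_j$. A simplex of $\B\pi$ is determined by its consecutive edges. So $\Phi$ acts on the simplices over $\id_{[q]}$ as $\Phi_{01}\times\dots\times\Phi_{q-1,q}$. The $2$-simplices over $(i,j,k)$ show that
\[
\Phi_{ik}(xy)=\Phi_{ij}(x)\,\Phi_{jk}(y)\qquad\text{for } i\leqslant j\leqslant k .
\]
Applying this to $(i,i,j)$ and $(i,j,j)$ gives $\Phi_{ij}(xy)=\Phi_{ii}(x)\,g\,\Phi_{jj}(y)$, where $g=\Phi_{ij}(1)$. By Lemma~\ref{absorbing},
\[
(\Phi_{ij})_*(e_i*e_j)=e'_i*\delta_g*e'_j=e'_i*e'_j .
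\]
Now (I) follows from (\ref{product}).
\end{proof}

\head{The fibers $K(\pi,n)$.}
Let $\pi$ be abelian and $n\geqslant2$. The $q$-simplices of $K(\pi,n)$ are the elements of the group $Z^n(\D[q],\pi)$ of normalized $n$-cocycles, and the structure maps are pull-backs. In particular $K(\pi,n)_n=\pi$. Every automorphism of $\D[q]\times K(\pi,n)$ over $\D[q]$ has the form
\begin{equation}\label{aut}
(\theta,z)\longmapsto\bigl(\theta,\;h\circ(z+\theta^*c)\bigr),
\end{equation}
where $h$ is an automorphism of $\pi$ and $c\in Z^n(\D[q],\pi)$. See \cite[Propositions 25.2 and 25.3]{May} or \cite[Theorem 5.1]{I}.

The next lemma is close to Theorem A of \cite{I}. Writing the means explicitly makes the unraveling used there unnecessary.

\begin{lemma}\label{higher}
For $n\geqslant2$, every locally trivial bundle with fiber $K(\pi,n)$ has a mean section.
\end{lemma}

\begin{proof}
By (\ref{aut}) with $q=0$, the set $\pi_v$ of $n$-simplices of $F_v$ has a canonical structure of an abelian group. Choose an invariant mean on each $\pi_v$. Given $(\sigma,t)$, the isomorphisms $t_j$ give invariant means $m_0,\dots,m_q$ on $\pi$.

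The group of normalized $(n-1)$-cochains of $\D[q]$ is a product of copies of $\pi$ indexed by the $n$-element subsets $I\subset[q]$. Order these subsets lexicographically, and put
\[
\nu^t=\bigotimes\nolimits_I\,m_{\min I},\qquad \mu^t=(\partial^*)_*\,\nu^t .
\]
An empty product is the unique mean on a point. The mean $\nu^t$ is invariant, and $\partial^*$ maps the group of normalized $(n-1)$-cochains onto $Z^n(\D[q],\pi)$. Hence $\mu^t$ is an invariant mean on the latter group.

Restriction to the $i$th face commutes with $\partial^*$ and omits the coordinates $I$ containing $i$. It preserves the order of the other coordinates. This proves (F).

Let $\Phi=(t')^{-1}\circ t$ be given by (\ref{aut}). Over each vertex of $\D[q]$ it acts by $h$, because $\theta^*c=0$ for constant $\theta$. So the means given by $t'$ are $h_*m_j$, and $\mu^{t'}=h_*\mu^t$ by (\ref{product}). On $q$-simplices $\Phi$ acts by $z\mapsto h\circ(z+c)$. Since $\mu^t$ is invariant, this map also takes $\mu^t$ to $h_*\mu^t$. This proves (I).
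\end{proof}

\section{Isometric embeddings induced by fibrations}\label{fibrations}

\head{Minimal fibrations.}
We use the following classical facts. Every Kan fibration contains a minimal Kan fibration as a fiberwise strong deformation retract \cite[Theorem 10.9]{May}. Over each component of the base, a minimal fibration is a locally trivial bundle whose fiber is a minimal Kan simplicial set \cite[Theorem 11.11]{May}. A minimal Kan simplicial set with contractible components is discrete. A connected one with $\pi_i=0$ for $i\neq n$ is isomorphic to $\B\pi_1$ if $n=1$, and to $K(\pi_n,n)$ if $n\geqslant2$ \cite[\S23]{May}.

Together with Lemmas~\ref{composition}, \ref{one}, and~\ref{higher}, these facts prove the following.

\begin{lemma}\label{em}
Let $n\geqslant1$. A Kan fibration whose fibers are non-empty, connected, and have $\pi_i=0$ for $i\neq n$ has a mean section. \qed
\end{lemma}

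\head{Components of fibers.}
For a Kan fibration $p\colon E\to B$ the sets $X_v=\pi_0(F_v)$ form a local system. If $\varepsilon$ goes from $v$ to $w$ and a lift of $\varepsilon$ goes from $x$ to $y$, then $\varepsilon^*[y]=[x]$. We say that $p$ is \emph{co-amenable} if there are means $\lambda_v\in\M(X_v)$ such that every $\varepsilon^*$ takes $\lambda_w$ to $\lambda_v$. For connected $B$ this says that $\pi_0(F)$ has a $\pi_1(B)$-invariant mean.

\begin{theorem}\label{fibration}
For a Kan fibration $p\colon E\to B$ with non-empty fibers the following are equivalent.
\begin{enumerate}
\item[(a)] $p$ is co-amenable.
\item[(b)] $p$ has a mean section.
\item[(c)] $p^*\colon\Hb^n(B,V)\to\Hb^n(E,p^*V)$ is an isometric embedding for all $n$ and all dual local systems $V$.
\item[(d)] $p^*\colon\Hb^1(B,V)\to\Hb^1(E,p^*V)$ is injective for all dual local systems $V$.
\end{enumerate}
\end{theorem}

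\begin{proof}
Assume (a), and consider the Postnikov tower
\[
E\to\dots\to E(n)\to E(n-1)\to\dots\to E(0)\to B
\]
of Lemma~\ref{tower}. For $n\geqslant1$ the map $E(n)\to E(n-1)$ has a mean section by Lemma~\ref{em}.

A minimal subfibration of $E(0)\to B$ has the discrete sets $X_v$ as fibers. In it, taking the $0$th vertex is a bijection from the lifts of $\sigma$ to $X_{v_\sigma}$. Under these bijections $\partial_i$ is the identity for $i>0$, and $\partial_0$ is the inverse of $\varepsilon_\sigma^*$. So the means $\lambda_{v_\sigma}$ form a mean section of this subfibration, and hence of $E(0)\to B$.

Composing as in Lemma~\ref{composition}, we get mean sections $\mu^{(n)}$ of $E(n)\to B$. In dimensions $q\leqslant n$ the maps $E\to E(n+1)\to E(n)$ are bijective. Hence for $\sigma\in B_q$ the mean $\mu^{(n)}_\sigma$ is a mean on the lifts of $\sigma$ to $E$, and it is the same for all $n\geqslant q$. These means form a mean section of $p$. This proves (b).

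By Lemma~\ref{retraction}, (b) implies (c). Obviously (c) implies (d).

Assume (d). We use the argument of Johnson's characterization of amenability. Let $V_v$ be the space of functionals on $\ell^\infty(X_v)$ vanishing on constants. It is the dual of $\ell^\infty(X_v)/\R$, and these spaces form a dual local system $V$. Choose points $x_v\in X_v$. For $\varepsilon$ going from $v$ to $w$ put
\[
c(\varepsilon)=\varepsilon^*\delta_{x_w}-\delta_{x_v}.
\]
This is a bounded cocycle with values in $V$. Its pull-back to $E$ is the coboundary of the bounded $0$-cochain $y\mapsto\delta_{x_{p(y)}}-\delta_{[y]}$. By (d), $c=\partial^*a$ for some $a\in C_b^0(B,V)$. The functionals $\kappa_v=\delta_{x_v}-a(v)$ satisfy $\varepsilon^*\kappa_w=\kappa_v$ and $\kappa_v(1)=1$. Let $|\kappa_v|$ be the absolute value in the Banach lattice $\ell^\infty(X_v)^*$. Then the means $\lambda_v=|\kappa_v|/\|\kappa_v\|$ show that (a) holds.
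\end{proof}

\begin{corollary}\label{connected}
A Kan fibration $p\colon E\to B$ with non-empty connected fibers induces isometric embeddings $\Hb^n(B,V)\to\Hb^n(E,p^*V)$, with left inverses of norm $\leqslant1$, for all dual local systems $V$. They are isomorphisms if $B$ is connected and the fundamental group of the fiber is boundedly acyclic.
\end{corollary}

\begin{proof}
Each $X_v$ is a point, so $p$ is co-amenable. Apply Theorem~\ref{fibration} and Lemma~\ref{retraction}. Under the additional assumptions $p^*$ is bijective by \cite[Theorem 1.2(iii)]{LMR}, applied to the system $p^*V$. That theorem covers every Banach local system on $E$ whose restriction to the fiber is constant and dual.
\end{proof}

\head{Remark.}
The Kan condition cannot be dropped. The map $\D[2]\to\D[2]/\partial\D[2]$ is surjective and its only fiber over a vertex is connected. For these finite simplicial sets bounded cohomology is ordinary cohomology, and the induced map in degree $2$ is $\R\to0$.

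\begin{corollary}\label{maps}
Let $f\colon K\to L$ be a map of connected Kan simplicial sets or of path-connected spaces. If the set of cosets $\pi_1(L)/f_*\pi_1(K)$ has an invariant mean, then $f^*\colon\Hb^*(L)\to\Hb^*(K)$ is an isometric embedding. If $f_*$ is surjective with boundedly acyclic kernel, then $f^*$ is an isometric isomorphism.
\end{corollary}

\begin{proof}
Passing to singular sets reduces the second setting to the first. The mapping path construction gives $f=p\circ j$, where $j$ is a homotopy equivalence and $p$ is a Kan fibration. Homotopy equivalences induce isometric isomorphisms. The components of the fiber $F$ of $p$ form the $\pi_1(L)$-set $\pi_1(L)/f_*\pi_1(K)$, so Theorem~\ref{fibration} gives the first assertion.

If $f_*$ is surjective, then $F$ is connected and $\pi_1(F)$ maps onto $\ker f_*$ with abelian kernel. By the Mapping theorem these two groups have the same bounded cohomology. Now apply Corollary~\ref{connected}.
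\end{proof}

\section{Bounded cohomology of free groups}\label{free}

\head{A subgroup of infinite rank.}
By Theorem~\ref{epi}, the bounded cohomology of every countable group is a retract of that of a free group of countably infinite rank. We pass to rank two by summing projections to cosets, as in \cite{HO,FPS}. Those papers treat hyperbolically embedded subgroups, which in $F_2$ are finitely generated, so we give a direct argument.

Let $F_2=\langle a\rangle*\langle b\rangle$ and $S=\{2^k-1\mid k\geqslant0\}$. Then $0\in S$, and a non-zero difference $j-i$ with $i,j\in S$ determines $i$ and $j$. Let $H$ be the subgroup generated by the elements $y_i=a^ib^{-i}$, $i\in S$.

\begin{lemma}\label{rank}
The group $H$ is free of countably infinite rank, and the restriction $\Hb^*(F_2)\to\Hb^*(H)$ is surjective.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the Bass--Serre tree of the free product. Its edges are the elements $g\in F_2$, and the edge $g$ joins the vertices $g\langle a\rangle$ and $g\langle b\rangle$. Let $o=\langle a\rangle$. Since $a^i=y_ib^i$, the sets of edges
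\[
\{ha^i\mid h\in H,\ i\in S\}\qquad\text{and}\qquad\{hb^i\mid h\in H,\ i\in S\}
\]
are equal. Let $Y$ be the $H$-invariant subgraph formed by them. Its vertices are $h\langle a\rangle$ and $h\langle b\rangle$ with $h\in H$. The edges $a^i$ and $y_i$ connect $o$ to $y_io$, so $Y$ is a subtree.

The total exponent sum vanishes on $H$. Hence $H$ meets $\langle a\rangle$ and $\langle b\rangle$ trivially, and the edges $a^i$ lie in different $H$-orbits. So $H$ acts freely on $Y$, and the quotient has two vertices and infinitely many edges. This proves the first assertion.

We claim that \emph{two distinct edges with a common vertex lie in $\gamma Y$ for at most one coset $\gamma H$}. By symmetry we may take the edges to be $g$ and $ga^k$, $k\neq0$. If both lie in $\gamma Y$, then $\gamma^{-1}g=ha^i$ and $\gamma^{-1}ga^k=h'a^j$ with $h,h'\in H$ and $i,j\in S$. Then $h^{-1}h'\in H\cap\langle a\rangle$, so $h=h'$ and $k=j-i$. This determines $i$, and $\gamma H=ga^{-i}H$. The claim follows.

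Suppose that vertices $x_0,x_1,x_2$ of $\mathcal T$ have pairwise distinct nearest-point projections to $\gamma Y$. Then their median $m$ is also the median of the projections. At least two of the projections differ from $m$. Hence $\gamma Y$ contains two of the initial edges of the segments $[m,x_0]$, $[m,x_1]$, $[m,x_2]$. By the claim, for given $x_0,x_1,x_2$ this happens for at most three cosets $\gamma H$. If $x_0,x_1,x_2\in Y$, it can happen only for the coset $H$.

Surjectivity is clear in degree $0$, and $\Hb^1(H)=0$. Let $n\geqslant2$, and represent a class in $\Hb^n(H)$ by a bounded alternating $H$-invariant homogeneous cocycle $c\colon H^{n+1}\to\R$. Let $\rho$ be the map from the vertices of $\mathcal T$ to $H$ which first projects to $Y$ and then sends $h\langle a\rangle$ and $h\langle b\rangle$ to $h$. It is $H$-equivariant. For $g_0,\dots,g_n\in F_2$ put
\[
\tilde c(g_0,\dots,g_n)=\sum_{\gamma H\in F_2/H}c\bigl(\rho(\gamma^{-1}g_0o),\dots,\rho(\gamma^{-1}g_no)\bigr).
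\]
Each term depends only on the coset and is a cocycle in $g_0,\dots,g_n$. Since $c$ is alternating, a term vanishes unless $g_0o,g_1o,g_2o$ have distinct projections to $\gamma Y$. So at most three terms are non-zero, and $\tilde c$ is an $F_2$-invariant cocycle with $\|\tilde c\|\leqslant3\|c\|$. If all $g_i\in H$, only the coset $H$ contributes, and its term is $c(g_0,\dots,g_n)$. Thus $\tilde c$ extends $c$.
\end{proof}

\begin{theorem}\label{universal}
Let $G$ be an acylindrically hyperbolic group.
\begin{enumerate}
\item[(a)] For every countable group $Q$ there is a surjective homomorphism of graded algebras $\Hb^*(G)\to\Hb^*(Q)$ of norm $\leqslant1$.
\item[(b)] For every $n\geqslant2$ the quotient of $\Hb^n(G)$ by the classes of seminorm zero has dimension at least the continuum.
\item[(c)] Some class in $\Hb^2(G)$ has all its cup powers non-zero.
\end{enumerate}
\end{theorem}

\begin{proof}
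The group $G$ contains a hyperbolically embedded subgroup $F_2\times A$ with $A$ finite; see \cite{Os} and \cite[Theorem 6.14]{DGO}. By \cite[Corollary 2]{FPS}, a bounded class of degree $\geqslant2$ on a hyperbolically embedded subgroup extends to $G$ if it is trivial in ordinary cohomology. The ordinary real cohomology of $F_2\times A$ vanishes in these degrees, and $F_2$ is a retract of $F_2\times A$. So the restriction $\Hb^*(G)\to\Hb^*(F_2)$ is surjective. Choose an epimorphism $H\to Q$. By Lemma~\ref{rank} and Theorem~\ref{epi}, the composition
\[
\Hb^*(G)\longrightarrow\Hb^*(F_2)\longrightarrow\Hb^*(H)\stackrel{T}{\longrightarrow}\Hb^*(Q)
\]
has the properties required in (a).

Let $\Gamma$ be the fundamental group of a closed oriented hyperbolic $n$-manifold. Its volume class $\alpha\in\Hb^n(\Gamma)$ pairs non-trivially with the fundamental cycle, and hence has positive seminorm \cite{Gr}. Let $Q$ be the free product of countably many copies of $\Gamma$, and let $r_i\colon Q\to\Gamma$ be the retraction onto the $i$th factor which kills the others. Restricting to the factors shows that the classes $r_i^*\alpha$ are linearly independent modulo classes of seminorm zero. The same is then true of any preimages under the map in (a). So the quotient in (b) is an infinite-dimensional Banach space, and (b) follows.

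For (c), apply (a) to Thompson's group acting on the circle. Its bounded cohomology is the polynomial algebra on the Euler class \cite{FLM,M3}.
\end{proof}

\begin{corollary}\label{dimension}
Every non-amenable group $G$ has a dual Banach module $V$ such that $\Hb^n(G,V)\neq0$ for all $n\geqslant2$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{universal}(b) for $F_2$ with Lemma~\ref{induction}.
\end{proof}

\appendix
\section{Two technical lemmas}

\head{The Postnikov tower of a fibration.}
Let $p\colon E\to B$ be a Kan fibration with non-empty fibers. For $n\geqslant0$ and $x,y\in E_q$, write $x\sim_ny$ if $p(x)=p(y)$ and $\theta^*x=\theta^*y$ for all non-decreasing $\theta\colon[m]\to[q]$ with $m\leqslant n$. Let $E(n)$ be the quotient simplicial set, and let $E(-1)=B$. The map $E\to E(n)$ is bijective in dimensions $\leqslant n$. This construction is due to Moore; see \cite[\S8]{May}.

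\begin{lemma}\label{tower}
For $n\geqslant0$ the map $E(n)\to E(n-1)$ is a Kan fibration with non-empty fibers, and these have $\pi_i=0$ for $i>n$. For $n\geqslant1$ the fibers are connected and also have $\pi_i=0$ for $i<n$. For $n=0$ their components form the same local system as those of the fibers of $p$.
\end{lemma}

\begin{proof}
First we show that $E\to E(n)$ is a Kan fibration. Consider a horn of $\D[q]$ in $E$ whose image in $E(n)$ is filled by the class of $y\in E_q$. If $q\leqslant n+1$, then the faces of the horn have dimension $\leqslant n$, and $y$ itself fills it. If $q\geqslant n+2$, then the horn contains the $n$-skeleton of $\D[q]$. Fill it by a simplex $x$ with $p(x)=p(y)$. Then $x\sim_ny$.

The inclusion of a vertex in a horn is anodyne, so every horn in $E(n)$ lifts to $E$. Since $E\to E(n-1)$ is a Kan fibration, it follows that $E(n)\to E(n-1)$ is one too. It is surjective on vertices.

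Let $i>n$, and consider an $i$-simplex of a fiber all of whose faces are degeneracies of one vertex $x$. A representative of it in $E$ has the same image in $B$ and the same $n$-skeleton as the degenerate $i$-simplex at $x$. So the two are equal in $E(n)$, and $\pi_i=0$. For $n\geqslant1$ a fiber has exactly one simplex in each dimension $<n$, which gives the second assertion. Finally, $E$ and $E(0)$ have the same vertices, and over each edge of $B$ their edges join the same pairs of vertices.
\end{proof}

\head{Induction from $F_2$.}
The next lemma combines the theorem of Gaboriau and Lyons \cite{GL} with the induction of Monod and Shalom \cite{MS}. Compare \cite{M2}.

\begin{lemma}\label{induction}
Every non-amenable group $G$ has a dual Banach module $V$ such that $\Hb^n(F_2)$ embeds in $\Hb^n(G,V)$ for all $n$.
\end{lemma}

\begin{proof}
By the Eckmann--Shapiro lemma \cite[Proposition 10.1.3]{M1} we may replace $G$ by a countable non-amenable subgroup. By \cite{GL}, there are free measure-preserving actions of $G$ and $F_2$ on a standard probability space $X$ such that $F_2$-orbits are contained in $G$-orbits. Let $\Omega=\{(x,y)\mid y\in Gx\}$, with its usual invariant measure. Let $G$ act on the first coordinate and $F_2$ on the second.

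These actions commute, are free, and have measurable fundamental domains. For $G$ take the diagonal. For $F_2$ take in each orbit the point $(x,gx)$ with $g$ least in a fixed enumeration of $G$. Hence $L^\infty(\Omega)$ is relatively injective for each of the two groups. So the rows and the columns of the double complex
\[
\ell^\infty\bigl(G^{i+1}\times F_2^{j+1},\,L^\infty(\Omega)\bigr)^{G\times F_2}
\]
are exact in positive degrees. It follows that
\[
\Hb^*\bigl(F_2,L^\infty(\Omega)^G\bigr)\cong\Hb^*\bigl(G,L^\infty(\Omega)^{F_2}\bigr).
\]
Now $L^\infty(\Omega)^G=L^\infty(X)$, and integration over $X$ splits off $\R$ as an $F_2$-module. Take $V=L^\infty(\Omega)^{F_2}$, which is the dual of $L^1(\Omega/F_2)$.
\end{proof}

\end{document}
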